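\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
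\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{\normalsize\textbf{MURPHY'S LAW FOR NONCOMMUTATIVE PROJECTIVE SPACES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every singularity of finite type over $\ZZ$ occurs on the moduli of noetherian Koszul Artin--Schelter regular algebras with the Hilbert series of a polynomial ring. Then we prove the same for the deformations of the Beilinson exceptional collections of these algebras. In particular, in every positive characteristic there are noncommutative projective spaces which do not lift to characteristic zero.
\end{abstract}

\section{Introduction}

A \emph{quantum polynomial algebra} of dimension $n$ over a field is a connected graded noetherian domain which is Koszul, is Artin--Schelter regular of global dimension $n$, and has Hilbert series $(1-t)^{-n}$. Such algebras are the homogeneous coordinate rings of noncommutative projective spaces. For $n=3$ they are classified (\cite{AS87}, \cite{ATV90}, \cite{BP93}). For $n=4$ the irreducible families of complex Calabi--Yau deformations of the polynomial ring are determined in \cite{Pym15}, and irreducible components of the moduli for larger $n$ are constructed in \cite{LS19} and \cite{MPS24}. These works leave open which singularities the moduli can have in general. For example, to my knowledge it was not known whether a quantum polynomial algebra in characteristic $p$ always lifts to characteristic zero. In this paper we determine the possible singularities: all of them occur.

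Following \cite{Vak06}, a \emph{singularity type} is a class of pointed schemes for the equivalence relation generated by smooth morphisms. Let $\cM_n$ be the $\ZZ$-scheme of quadratic algebras on $n$ given generators whose components of degrees $2$ and $3$ are locally free of the same ranks as for the polynomial ring (definition \ref{def-moduli}).

\begin{theorem}\label{thm0-1}\emph{($=$ theorem \ref{thm-murphy})}
Every singularity type of finite type over $\ZZ$ occurs at a point of $\cM_n$ for some $n$. One can choose the point so that it specializes to the polynomial ring, and so that over an open neighborhood of it the universal algebra is flat and its geometric fibers are quantum polynomial algebras.
\end{theorem}

The space attached to a quantum polynomial algebra $A$ is the category $\mathrm{qgr}(A)$, and a priori this category may deform in ways in which $A$ does not. Its derived category has a strong full exceptional collection $(\mathcal{O},\dots,\mathcal{O}(n-1))$, whose endomorphism algebra is the \emph{Beilinson algebra}
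\[
B(A)=\bigoplus_{0\leq i\leq j\leq n-1}A_{j-i}
\]
(\cite{BP93}, \cite{MM11}). We refer to \cite{DL11} for the relation between deformations of such categories and of their exceptional collections. Our second theorem says that passing to $B(A)$ does not improve the singularities.

\begin{theorem}\label{thm0-2}\emph{(see theorem \ref{thm-versal})}
The neighborhood in theorem \ref{thm0-1} can be chosen so that, for each of its geometric points $A$, the graded algebra $A$ and the finite dimensional algebra $B(A)$ have the same versal deformation ring up to adjoining formal variables.
\end{theorem}

\begin{corollary}\label{cor0}\emph{($=$ corollary \ref{cor-lift})}
\begin{enumerate}
\item[(i)] For each prime $p$ and each $e\geq 1$ there is a quantum polynomial algebra $A$ over $\overline{\mathbb{F}}_p$ which lifts to $W_e(\overline{\mathbb{F}}_p)$, such that neither $A$ nor $B(A)$ lifts to a noetherian local ring with residue field $\overline{\mathbb{F}}_p$ in which $p^e\neq 0$.
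\item[(ii)] For some $n$, the scheme $\cM_n\otimes\QQ$ has a generically nonreduced irreducible component whose general point is a quantum polynomial algebra.
\end{enumerate}
\end{corollary}

As in \cite{Vak06}, the singularities come from Mn\"ev's theorem on configurations of points and lines. We encode a configuration in the Jacobi identity of a nilpotent Lie algebra and take the homogenized enveloping algebra. The difficulty is that a deformation of this algebra need not be an enveloping algebra, so it could escape the incidence relations. We remove the unwanted deformations in two steps. First we adjoin generators which act as partial derivatives. They force every multigraded deformation to be a cocycle twist of the algebra of a configuration. Then we twist by a generic cocycle, which forces every deformation to be multigraded.

The twists are those of \cite{AST91} and \cite{Zha96}. The calculation behind the second step is a version of the known calculation of the Hochschild (co)homology of skew polynomial rings, see \cite{Wam93} and \cite{MPS24}. Passing pathologies from a torus fixed locus to the ambient moduli space is also the strategy of \cite{Jel20} for Hilbert schemes of points, where the mechanism is different.

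The sections are arranged as follows. In section 2 we define the moduli schemes and show that a generic twist has only homogeneous deformations. In section 3 we attach algebras to configurations, and in section 4 we compute their homogeneous deformations. Section 5 contains the proofs of the statements above, and section 6 lists some questions.\\

\noindent\textbf{Notations}\quad
Base rings are commutative, and $\Bbbk$ is an algebraically closed field of arbitrary characteristic. Deformations and lifts are flat, and those of a graded algebra are graded. The word \emph{degree} refers to the usual grading, while \emph{weight} and \emph{homogeneous} refer to a grading by a lattice $\Lambda$. The weight of $f$ is written $|f|$. The tangent space of a $\ZZ$-scheme at a $\Bbbk$-point is that of its fiber over $\Bbbk$.

\section{Quadratic algebras and generic twists}

In this section we reduce the local study of the moduli at a generic twist to the study of a torus fixed locus.

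\subsection{The moduli schemes}

Let $V$ be the free $\ZZ$-module with basis $x_1,\dots,x_n$, where $n\geq 5$. Let $\Gr$ be the Grassmannian of subbundles of rank $\binom n2$ of $V\otimes V$. A point $Q\in\Gr(R)$ defines the quadratic $R$-algebra generated by $V_R$ with relations $Q$. For $Q,Q'\in\Gr(R)$ put
\[
A_3(Q,Q')=V_R^{\otimes 3}/(Q\otimes V_R+V_R\otimes Q').
\]
We call $(Q,Q')$ \emph{compatible} if this module is locally free of rank $\binom{n+2}{3}$. This is a rank condition on a map of vector bundles, so it defines a locally closed subscheme of $\Gr\times\Gr$.

\begin{definition}\label{def-moduli}
Let $\cM_n\subset\Gr$ be the scheme of those $Q$ for which $(Q,Q)$ is compatible. Let $\cB_n\subset\Gr^{n-2}$ be the scheme of sequences $(Q_1,\dots,Q_{n-2})$ in which all pairs $(Q_i,Q_{i+1})$ are compatible. We embed $\cM_n$ in $\cB_n$ diagonally.
\end{definition}

The group $\GL(V)$ acts on $\cM_n$, and $\GL(V)^{n-1}$ acts on $\cB_n$ by $Q_i\mapsto(g_i\otimes g_{i+1})Q_i$. In this section $(M,Y,G)$ stands for either of the triples
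\[
(\cM_n,\ \Gr,\ \GL(V)),\qquad(\cB_n,\ \Gr^{n-2},\ \GL(V)^{n-1}).
\]

Let $Q\in\cM_n(\Bbbk)$, with algebra $A$, and put $K=(Q\otimes V_\Bbbk)\cap(V_\Bbbk\otimes Q)$. For $M=\cB_n$ consider the complex
\begin{equation}\label{tangent}
C^1=\End(V_\Bbbk)^{n-1}\xrightarrow{d}C^2=\Hom(Q,A_2)^{n-2}\xrightarrow{d}C^3=\Hom(K,A_3)^{n-3},
\end{equation}
\[
(d\psi)_i=\psi_i\otimes 1+1\otimes\psi_{i+1},\qquad(d\varphi)_i=\varphi_i\otimes 1-1\otimes\varphi_{i+1}.
\]
For $M=\cM_n$ we take the subcomplex of constant sequences. In both cases $C^2=T_QY$, and the first map is the differential of the orbit map. By the usual description of the tangent space of a constant rank locus, the kernel of the second map is $T_QM$.

\subsection{Twists}

Let $\Lambda$ be a lattice of rank $r\geq 5$ with an ordered basis $\varepsilon_1,\dots,\varepsilon_r$. Suppose that the $x_l$ are given weights $\lambda_l$ which generate $\Lambda$. Then $T=\Hom(\Lambda,\Gm)$ acts on $V$ and on $M$. The fixed subscheme $M^T$ consists of the points whose spaces of relations are homogeneous.

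Let $\Theta$ be the torus of bicharacters $\theta:\Lambda\times\Lambda\to\Gm$ with $\theta(\varepsilon_i,\varepsilon_j)=1$ for $i\geq j$. The formula
\[
\omega_\theta(\lambda,\lambda')=\theta(\lambda,\lambda')/\theta(\lambda',\lambda)
\]
identifies $\Theta$ with $\Hom(\wedge^2\Lambda,\Gm)$. The \emph{twist} $A^\theta$ of a $\Lambda$-graded algebra $A$ has the same underlying module, with the product $f*g=\theta(|f|,|g|)fg$. Let $D_m$ be the automorphism of $V^{\otimes m}$ which multiplies $x_{l_1}\otimes\cdots\otimes x_{l_m}$ by $\prod_{a<b}\theta(\lambda_{l_a},\lambda_{l_b})$. If $A$ has homogeneous relations $Q$, then $A^\theta$ has relations $Q^\theta=D_2^{-1}Q$. Moreover $D_3$ takes $Q^\theta\otimes V$ to $Q\otimes V$, and $V\otimes Q^\theta$ to $V\otimes Q$. Thus $\Theta$ acts on $M^T$. This action commutes with that of the weight preserving elements of $G$.

\begin{definition}
We call $\theta\in\Theta(\Bbbk)$ \emph{generic} if, for every nonzero weight of the form $\nu=\lambda_a+\lambda_b-\lambda_c-\lambda_d$, the scalars $\omega_\theta(\nu,\lambda_l)$, $1\leq l\leq n$, take at least four different values.
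\end{definition}

\begin{lemma}\label{lem-generic}
The generic points are those of an open subscheme $\Theta^\circ\subset\Theta$ which is dense in every fiber over $\Spec\ZZ$.
\end{lemma}
\begin{proof}
There are finitely many $\nu$, and each imposes an open condition. The images of the $\lambda_l$ span $\Lambda_\QQ/\QQ\nu$, which has dimension at least $4$, so four of these images are distinct. If $\lambda_l$ and $\lambda_{l'}$ have distinct images, then $\nu\wedge(\lambda_l-\lambda_{l'})$ is a nonzero character of $\Theta$. It is therefore not identically $1$ on any geometric fiber.
\end{proof}

\subsection{Deformations of a generic twist}

Let $Q_0$ be the span of the tensors $x_a\otimes x_b-x_b\otimes x_a$. Its algebra is the polynomial ring. At a homogeneous point the complex (\ref{tangent}) is a direct sum of complexes $C_\nu$, where $C_\nu$ consists of the maps raising weights by $\nu$.

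\begin{lemma}\label{lem-koszul}
Let $\theta$ be generic. At the point $Q_0^\theta$, for every $\nu\neq 0$, the sequence
\begin{equation}\label{exact}
0\to C^1_\nu\to C^2_\nu\to C^3_\nu
\end{equation}
is exact.
\end{lemma}
\begin{proof}
Put $\kappa_l=\theta(\nu,\lambda_l)$ and $\kappa'_l=\theta(\lambda_l,\nu)$. For a sequence $f=(f_i)$ define the sequence $\partial_lf$, shorter by one, by
\[
(\partial_lf)_i=\kappa_lf_i-\kappa'_lf_{i+1}.
\]
For $M=\cM_n$ this operator is the scalar $\kappa_l-\kappa_l'$. By means of $D_2$ and $D_3$, we identify the elements of $C^p_\nu$ with sequences of maps $\wedge^pV_\Bbbk\to S^pV_\Bbbk$ of weight $\nu$. Under conjugation by $D_3$, the map $\varphi\otimes 1$ acquires the factor $\kappa_l$ on tensors ending in $x_l$, and $1\otimes\varphi$ acquires the factor $\kappa'_l$ on tensors beginning with $x_l$. The same holds for $\psi$ and $D_2$. Hence the differentials become
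\begin{align*}
(d\psi)(x_a,x_b)&=x_b\,\partial_b\psi(x_a)-x_a\,\partial_a\psi(x_b),\\
(d\varphi)(x_a,x_b,x_c)&=x_a\,\partial_a\varphi(x_b,x_c)+x_b\,\partial_b\varphi(x_c,x_a)+x_c\,\partial_c\varphi(x_a,x_b).
\end{align*}
Up to sign, both are exterior multiplication by $\sum_lx_l\,\partial_l\,x_l^*$.

They preserve the $\ZZ^n$-grading in which $x_l$ has multidegree $\mathbf{e}_l$ and $x_l^*$ has multidegree $-\mathbf{e}_l$. Let $\mathbf{m}$ be a multidegree occurring in $C^1_\nu$ or $C^2_\nu$. Its entries are at least $-1$ and have sum zero, and $\mathbf{m}\neq 0$. So $J=\{l:m_l=-1\}$ has one or two elements. The part of multidegree $\mathbf{m}$ is the Koszul cochain complex of the commuting operators $\partial_l$, $l\notin J$, beginning in degree $|J|$. Since $\theta$ is generic, the ratios $\kappa_l/\kappa'_l$ with $l\notin J$ take at least two values.

For $M=\cM_n$, one of these $\partial_l$ is a nonzero scalar, and the Koszul complex is exact. For $M=\cB_n$, a linear change of the Koszul variables replaces the operators by $\partial',\partial'',0,\dots,0$, where $\partial'$ deletes the last term of a sequence and $\partial''$ deletes the first. A sequence of length at least $2$ killed by both is zero, so the first Koszul differential is injective. This settles the case $|J|=2$.

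If $|J|=1$, a cocycle in degree $2$ is a tuple $(f',f'',g_3,g_4,\dots)$ of sequences of length $n-2$, with $\partial''f'=\partial'f''$ and $\partial'g_l=\partial''g_l=0$. Thus the $g_l$ vanish, and $f',f''$ glue to a sequence $f$ of length $n-1$ with $\partial'f=f'$ and $\partial''f=f''$.
\end{proof}

Let $\mathfrak{n}=\bigoplus_{\nu\neq 0}(\Lie G)_\nu$. Let $N\subset G$ be the scheme of invertible elements of the affine space $1+\mathfrak{n}$. It is smooth over $\ZZ$.

\begin{proposition}\label{prop-slice}
Let $Q\in\cM_n^T(\Bbbk)$. Suppose that there is a morphism $\mathbb{A}^1_\Bbbk\to\cM_n^T$, $\hbar\mapsto Q_\hbar$, with value $Q_0$ at the origin, such that every $Q_\hbar$ with $\hbar\neq 0$ is obtained from $Q$ by rescaling the generators. Then for generic $\theta$, the action morphism
\[
N\times M^T\to M
\]
is \'etale at $(1,Q^\theta)$.
\end{proposition}
\begin{proof}
Along the curve $Q_\hbar^\theta$, the complexes $C_\nu$ form a complex of vector bundles. By lemma \ref{lem-koszul} and semicontinuity, (\ref{exact}) is exact for some $\hbar\neq 0$, and hence at $q:=Q^\theta$. So $\mathfrak{n}_\Bbbk$ maps isomorphically onto $\bigoplus_{\nu\neq 0}(T_qM)_\nu$.

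The rest is a slice argument. A standard chart of $Y$ containing $q$ is a $T$-stable affine space over $\ZZ$ with homogeneous coordinates. Choose coordinates $f_1,\dots,f_d$ of nonzero weights whose differentials restrict to a basis of the dual of the image of $\mathfrak{n}_\Bbbk$. Let $S$ be their zero scheme. Then $N\times S\to Y$ is a morphism of smooth $\ZZ$-schemes which is bijective on tangent spaces at $(1,q)$, so it is \'etale there. Since $M$ is $G$-stable, its inverse image is $N\times(S\cap M)$. It remains to prove that $S\cap M$ coincides with $M^T$ near $q$.

The scheme $S\cap M$ is open in a $T$-stable closed subscheme $\Spec O$ of $S$. Its tangent space at $q$ has weight zero, by the choice of the $f_i$. Let $I\subset O$ be the ideal generated by the elements of nonzero weight, and let $\mathfrak{q}\subset O\otimes\Bbbk$ be the ideal of $q$. For $\nu\neq 0$ we have
\[
(I\otimes\Bbbk)_\nu=\mathfrak{q}_\nu=(\mathfrak{q}^2)_\nu\subset\mathfrak{q}\cdot(I\otimes\Bbbk),
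\]
because a product of two homogeneous elements with nonzero total weight has a factor of nonzero weight. So the fiber of the module $I$ at $q$ is zero, and $I$ vanishes near $q$ by Nakayama's lemma. As $I$ defines $M^T$ near $q$, we are done.
\end{proof}

\section{Algebras associated to configurations of points and lines}

\subsection{Incidence schemes}

A \emph{configuration} consists of finite sets $\cP$ of points and $\cL$ of lines, an incidence relation written $P\in L$, and four distinguished points $P_1,\dots,P_4\in\cP$. Its \emph{incidence scheme}
\[
Z\subset(\PP^2_\ZZ)^{\cP}\times(\PP^{2\vee}_\ZZ)^{\cL}
\]
is the locally closed subscheme on which $P_1,\dots,P_4$ are the standard projective frame, the point $P$ lies on the line $L$ if $P\in L$, and it is disjoint from the line $L$ if $P\notin L$.

\begin{theorem}\label{thm-mnev}\emph{(\cite{Mn88}, \cite[section 3]{Vak06}, \cite{LV13})}
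Every singularity type of finite type over $\ZZ$ occurs on an incidence scheme.
\end{theorem}

The references impose some further open conditions, so that their schemes are open in ours. We will always assume that
\begin{equation}\label{assumption}
\text{every line misses at least two points, and every point is missed by a line.}
\end{equation}
The first condition holds whenever $Z\neq\emptyset$, as a line contains at most two points of the frame. To obtain the second, add a line missing all the points. This replaces $Z$ by a scheme smooth and surjective over it, so theorem \ref{thm-mnev} remains true.

Fix a configuration. Let $U=\ZZ^3$, and let $X$ be the set of symbols $a_P,b_P$ for $P\in\cP$ and $t_L$ for $L\in\cL$.

\begin{definition}\label{def-J}
A \emph{system of constants} over a ring $R$ consists of vectors $u_P\in U_R$, linear forms $\ell_L\in U_R^\vee$, scalars $c_{PL},d_{PL}$ for $P\notin L$, and scalars $c_x$ for $x\in X$, such that
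\begin{equation}\label{jacobi}
\ell_L(u_P)=\begin{cases}0&\text{if }P\in L,\\ c_{PL}d_{PL}&\text{if }P\notin L.\end{cases}
\end{equation}
Let $\cJ$ be the scheme of systems in which all the scalars are units, all $u_P$ and $\ell_L$ are unimodular, and any three of $u_{P_1},\dots,u_{P_4}$ form a basis.
\end{definition}

The scheme $\cJ$ is a torsor under a split torus over $Z\times\mathrm{PGL}_3$. In particular $\cJ\to Z$ is smooth and surjective with geometrically irreducible fibers.

\subsection{The algebras}

\begin{construction}\label{constr}
Let $\Lambda$ be the lattice with basis $\zeta,\mu$, $\alpha_P$ ($P\in\cP$), $\tau_L$ ($L\in\cL$), $\eta_x$ ($x\in X$). Let $V$ have the following generators, where $u_1,u_2,u_3$ is the basis of $U$, and where $v_{PL}$ exists only for $P\notin L$.
\[
\begin{array}{c|c|c}
\text{generator}&\text{weight}&\text{height}\\ \hline
z&\zeta&0\\
a_P&\alpha_P&1\\
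b_P&\zeta+\mu-\alpha_P&1\\
t_L&\tau_L&1\\
u_1,u_2,u_3&\mu&2\\
v_{PL}&\mu+\tau_L-\alpha_P&2\\
w_L&\mu+\tau_L-\zeta&3\\ \hline
y_x\ (x\in X)&\eta_x&\\
s_x\ (x\in X)&2\eta_x-|x|&
\end{array}
\]
For a system of constants $j$ over $R$, let $A(j)$ be the $R$-algebra on these generators with the relations
\begin{equation}\label{relations}
\begin{gathered}
{}[a_P,b_P]=zu_P,\qquad[t_L,u]=\ell_L(u)\,zw_L\quad(u\in U),\\
[t_L,b_P]=c_{PL}\,zv_{PL},\qquad[a_P,v_{PL}]=d_{PL}\,zw_L\quad(P\notin L),\\
[s_x,x]=c_x\,y_x^2\quad(x\in X),
\end{gathered}
\end{equation}
all other pairs of generators commuting. These relations are homogeneous. We denote their span by $Q(j)$, and the rank of $V$ by $n$.
\end{construction}

The generators other than $y_x,s_x$ will be called \emph{core generators}. They span a submodule $V'\subset V$, and their weights span the sublattice $\Lambda'$ with basis $\zeta,\mu,\alpha_P,\tau_L$. The height is a linear function on $\Lambda'$. All nonzero weight spaces of $V$ other than $U$ have rank one. Put
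\[
E'=\{z,\ b_{P_1}\}\cup\{a_P\}_{P\in\cP}\cup\{t_L\}_{L\in\cL},\qquad E=E'\cup\{y_x\}_{x\in X}.
\]
The weights of the elements of $E'$ form a basis of $\Lambda'$, and those of $E$ form a basis of $\Lambda$. We use the latter, in any order, to define $\Theta$.

\begin{lemma}\label{lem-ore}
For any ordering of the generators, the ordered monomials form an $R$-basis of $A(j)$. If $R$ is a field, then $A(j)^\theta$ is a quantum polynomial algebra for every $\theta\in\Theta(R)$.
\end{lemma}
\begin{proof}
Start with the commutative polynomial ring on the generators $z,y_x,w_L,v_{PL},u_i,b_P$. Adjoin successively the $a_P$, the $t_L$ and the $s_x$ as Ore extensions, with the derivations prescribed by (\ref{relations}). We must check that each derivation respects the earlier relations.

The derivations of the $a_P$ kill $z$, $U$ and all $w_L$, so they commute with each other. The derivation of $t_L$ sends $[a_P,b_P]-zu_P$ to
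\[
\big(c_{PL}d_{PL}-\ell_L(u_P)\big)z^2w_L,
\]
where the first term is absent if $P\in L$. This vanishes by (\ref{jacobi}). On each of the other earlier relations it vanishes term by term. Finally, $x\in X$ occurs in the relations only inside commutators, so $x\mapsto c_xy_x^2$ defines a derivation, $y_x$ being central.

Thus $A(j)$ is an iterated Ore extension. Filter it by giving $z,y_x$ level zero and the other generators level one. The associated graded ring is the commutative polynomial ring, which gives the first assertion.

The twist $A(j)^\theta$ is again an iterated graded Ore extension in $n$ variables of degree one, now with diagonal automorphisms. Over a field it is therefore a noetherian domain with Hilbert series $(1-t)^{-n}$, and it is Artin--Schelter regular of global dimension $n$ \cite{AST91}. Its quadratic relations form a Gr\"obner basis for the order in which the generators were adjoined, so it is Koszul \cite[chapter 4]{PP05}.
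\end{proof}

We obtain a morphism
\begin{equation}\label{map}
\cJ\times\Theta\to\cM_n^T,\qquad(j,\theta)\mapsto Q(j)^\theta.
\end{equation}

\begin{remark}\label{rem-degeneration}
Let $j\in\cJ(\Bbbk)$. Multiplying all its constants by $\hbar$ gives a system $\hbar j$ over $\Bbbk[\hbar]$. For $\hbar=0$ the algebra is the polynomial ring. For $\hbar\neq 0$ it is obtained from $A(j)$ by rescaling $z$ and the $s_x$, and $\hbar j$ is a point of $\cJ$ with the same image in $Z$ as $j$. So proposition \ref{prop-slice} applies to $Q(j)$.
\end{remark}

\section{Homogeneous deformations}

\subsection{Graded algebras}

The main result of this section is the following.

\begin{theorem}\label{thm-homogeneous}
The morphism \eqref{map} is \'etale.
\end{theorem}

The morphism is $\Theta$-equivariant, so it suffices to work at a point $(j,1)$ with $j\in\cJ(\Bbbk)$. Fix an artinian local ring $(R,\fm)$ with residue field $\Bbbk$, and a point $Q\in\cM_n^T(R)$ lifting $Q(j)$. By the infinitesimal criterion, we have to show that $Q=Q(\tilde\jmath)^\theta$ for a unique $R$-point $(\tilde\jmath,\theta)$ lifting $(j,1)$.

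Let $\cA$ be the quadratic algebra with relations $Q$. All computations take place in degrees at most $3$. In these degrees $\cA$ is free, and the ordered monomials form a basis for any ordering of the generators. Since $A(j)$ is a domain, multiplication by a generator $\cA_2\to\cA_3$ is injective modulo $\fm$, hence injective. So we may cancel generators in identities of degree $3$.

The $\eta_x$-coordinates of the weights of all generators are nonnegative. Hence the part $\cA'$ of $\cA$ with weights in $\Lambda'$ is the quadratic algebra on $V'_R$ with relations $Q'=Q\cap(V'_R\otimes V'_R)$. A character $\Lambda'\to R^\times$ acts on $\cA'$ by an automorphism, which we denote by the same letter.

\begin{lemma}\label{lem-aut}
Let $g$ be a weight preserving automorphism of $V'_R$ which preserves $Q'$ and is congruent to $1$ modulo $\fm$. Then $g$ is given by a character of $\Lambda'$.
\end{lemma}
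\begin{proof}
After composing with a character, we may assume that $g$ fixes the elements of $E'$. Suppose $g\equiv 1$ modulo $\fm^i$, where $i\geq 1$. The components of $g-1$ in a basis of $\fm^i/\fm^{i+1}$ define weight preserving derivations $D$ of $\cA'\otimes_R\Bbbk$ which kill $E'$. It suffices to show that any such $D$ is zero.

Write $Db_P=\beta_Pb_P$. The first relation of (\ref{relations}) gives $Du_P=\beta_Pu_P$. Since $u_{P_1},\dots,u_{P_4}$ form a projective frame, $D$ is a scalar on $U$. This scalar is $\beta_{P_1}=0$. So $D$ kills $U$ and all $b_P$. By the third and fourth relations it kills all $v_{PL}$ and $w_L$.
\end{proof}

The next lemma shows that the generators $s_x$ still provide partial derivatives after deformation. Write $x^*$ for the coordinate function of $x\in X$ on $V'_R$.

\begin{lemma}\label{lem-derivative}
For each $x\in X$ there are characters $\gamma_x,\sigma_x$ of $\Lambda'$, congruent to $1$ modulo $\fm$, and a unit $\tilde c_x$, such that for $\xi\in V'_R$,
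\begin{equation}\label{ys}
y_x\xi=\gamma_x(\xi)y_x,\qquad s_x\xi=\sigma_x(\xi)s_x+\tilde c_x\,x^*(\xi)\,y_x^2.
\end{equation}
Put $\rho_x=\sigma_x^{-1}\gamma_x^2$. Then there is a well-defined linear map
\[
\delta_x:\cA'_2\to V'_R,\qquad\delta_x(\xi\xi')=x^*(\xi')\,\xi+x^*(\xi)\,\rho_x(\xi').
\]
\end{lemma}
\begin{proof}
Let $\xi\in V'_R$ be homogeneous. The quadratic monomials of weight $|y_x|+|\xi|$ are the $\xi'y_x$ with $|\xi'|=|\xi|$. Those of weight $|s_x|+|\xi|$ are the $\xi's_x$ with $|\xi'|=|\xi|$, together with $y_x^2$ if $|\xi|=|x|$. So (\ref{ys}) holds for certain weight preserving automorphisms $\gamma_x,\sigma_x$ of $V'_R$ congruent to $1$. We compute
\begin{align*}
y_x\xi\xi'&=\gamma_x(\xi)\gamma_x(\xi')\,y_x,\\
s_x\xi\xi'&=\sigma_x(\xi)\sigma_x(\xi')\,s_x+\tilde c_x\big(x^*(\xi')\sigma_x(\xi)+x^*(\xi)\gamma_x^2(\xi')\big)y_x^2.
\end{align*}
By the monomial basis, the map $\cA'_2\oplus V'_R\to\cA_3$, $(f,\xi)\mapsto fs_x+\xi y_x^2$, is injective. Apply the two identities to an element of $Q'$. We find that $\gamma_x$ and $\sigma_x$ preserve $Q'$, so they are characters by lemma \ref{lem-aut}. We also find that the expression in the large parentheses vanishes on $Q'$. Applying $\sigma_x^{-1}$ to this expression gives $\delta_x$.
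\end{proof}

Let $\cK\subset\cA'_2$ be the span of the products of two core generators outside $X$. For $x\in X$ and $\xi\in V'_R$ put
\[
[x,\xi]_\rho=x\xi-\rho_x(\xi)x.
\]

\begin{lemma}\label{lem-K}
\begin{enumerate}
\item[(i)] For any ordering, $\cK$ is spanned by the ordered monomials in the core generators outside $X$.
\item[(ii)] If $x\in X$ and $\xi\neq x$ is a core generator, then $[x,\xi]_\rho\in\cK$.
\item[(iii)] For distinct $x,x'\in X$ we have $\rho_x(|x'|)\,\rho_{x'}(|x|)=1$.
\item[(iv)] There is a character $\gamma_z$ of $\Lambda'$ such that $z\xi=\gamma_z(\xi)z$ for $\xi\in V'_R$. Moreover $\gamma_z(|x|)=\rho_x(\zeta)^{-1}$ for $x\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x\in X$, the only quadratic monomial of weight $2|x|$ is $x^2$. For $a_P$ this follows from the $\alpha_P$-coordinate, for $b_P$ from the $\alpha_P$- and $\tau$-coordinates, and for $t_L$ from the $\tau_L$- and $\mu$-coordinates. So no such square occurs in the elements considered below.

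The map $\delta_x$ kills the ordered monomials not involving $x$. It sends those involving $x$, other than $x^2$, to unit multiples of distinct generators. Thus an element killed by $\delta_x$, in which $x^2$ does not occur, has no monomial involving $x$.

A product of two core generators outside $X$ is killed by all $\delta_x$, which proves (i). The same applies to $[x,\xi]_\rho$ if $\xi\notin X$. If $\xi=x'\in X$, then $[x,x']_\rho$ is killed by $\delta_{x''}$ for all $x''\neq x'$, including $x''=x$. So its monomials involve no element of $X$ except possibly $x'$. But a monomial of weight $|x|+|x'|$ involving $x'$ also involves $x$. This proves (ii). Applying $\delta_{x'}$ to $[x,x']_\rho\in\cK$ now gives (iii).

For (iv), order the generators with $z$ last. The module $\cK$ has no part of height $1$, so $[x,z]_\rho=0$ for $x\in X$. By (i), its parts of heights $2$ and $3$ lie in $V'_Rz$. So $z\xi=\gamma_z(\xi)z$ for a weight preserving automorphism $\gamma_z$ of $V'_R$ congruent to $1$. Cancelling $z$ shows that $\gamma_z$ preserves $Q'$, and lemma \ref{lem-aut} applies.
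\end{proof}

We now normalize $\cA$ by a twist. For distinct $e,e'\in E$ there is a unique $q(e,e')\in 1+\fm$ with
\begin{equation}\label{q}
ee'-q(e,e')\,e'e\in\cK,
\end{equation}
and $q(e,e')q(e',e)=1$. This follows from lemmas \ref{lem-derivative} and \ref{lem-K}, together with the fact that $y_xy_{x'}$ is the only monomial of its weight. Twisting by $\theta$ preserves $\cK$ and multiplies $q(e,e')$ by $\omega_\theta(|e|,|e'|)$. So there is exactly one $\theta\in\Theta(R)$, congruent to $1$, such that all the $q(e,e')$ of $\cA^{\theta^{-1}}$ are equal to $1$.

We replace $\cA$ by this twist. Then $\gamma_z$ and the $\gamma_x$ are trivial on a basis of $\Lambda'$. Thus $z$ and the $y_x$ commute with each other and with $V'_R$, and $\rho_x(\zeta)=1$.

\begin{lemma}\label{lem-table}
Let $x\in X$ and let $\xi\neq x$ be a core generator. Then $[x,\xi]_\rho=0$ except for the following pairs, taken in either order when both members lie in $X$:
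\begin{gather*}
[a_P,b_P]_\rho=z\tilde u_P,\qquad[t_L,u]_\rho=\tilde\ell_L(u)\,zw_L\quad(u\in U),\\
[t_L,b_P]_\rho=\tilde c_{PL}\,zv_{PL},\qquad[a_P,v_{PL}]_\rho=\tilde d_{PL}\,zw_L\quad(P\notin L).
\end{gather*}
The constants with a tilde lift the corresponding constants of $j$.
\end{lemma}
\begin{proof}
By lemma \ref{lem-K} we look for monomials of $\cK$ of weight $|x|+|\xi|$. There are none of height $1$. Those of height $2$ are $zu_i$ and $zv_{PL}$, of weights $\zeta+\mu$ and $\zeta+\mu+\tau_L-\alpha_P$. In this case the $\mu$-coordinate shows that exactly one of $x,\xi$ is some $b_{P'}$, and we get the first and third pairs. The monomials of height $3$ are the $zw_L$, of weight $\mu+\tau_L$, and we get the second and fourth pairs.

There remains the case $\xi=w_L$, of total height $4$. The monomials of $\cK$ of height $4$ are products of two generators of height $2$, so their weights have $\zeta$-coordinate zero. Hence $[x,w_L]_\rho=0$ unless $x=b_P$ for some $P$. In that case use (\ref{assumption}) to choose $P'\neq P$ with $P'\notin L$. We already know that
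\[
[b_P,a_{P'}]_\rho=[b_P,v_{P'L}]_\rho=0,
\]
and that $zw_L$ is a unit multiple of $[a_{P'},v_{P'L}]_\rho$. Since $\rho_{b_P}$ is a character, it follows that $b_P\,zw_L=\rho_{b_P}(|w_L|)\,zw_L\,b_P$. Cancelling $z$ gives $[b_P,w_L]_\rho=0$.
\end{proof}

\begin{lemma}\label{lem-rho}
All the characters $\rho_x$ and $\sigma_x$ are trivial.
\end{lemma}
\begin{proof}
Put $\epsilon_x=\rho_x(|x|)$. Fix a pair $P\notin L$, and write $a,b,t,u,v,w$ for $a_P,b_P,t_L,\tilde u_P,v_{PL},w_L$. Then
\[
|u|=|a|+|b|-\zeta,\qquad|v|=|b|+|t|-\zeta,\qquad|w|=|a|+|b|+|t|-2\zeta.
\]
By lemma \ref{lem-table}, $zu$ is a linear combination of $ab$ and $ba$, and $[a,u]_\rho=[b,u]_\rho=0$. Therefore
\[
zu\cdot u=(\rho_a\rho_b)(|u|)\,u\cdot zu.
\]
Since $zu^2$ is nonzero modulo $\fm$, we get $(\rho_a\rho_b)(|u|)=1$. By lemma \ref{lem-K} (iii) this says $\epsilon_a\epsilon_b=1$. The same argument with $b,t,v$ gives $\epsilon_b\epsilon_t=1$.

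Next, $zv$ is a linear combination of $tb$ and $bt$. Moving it past $w$ and cancelling $z$, we obtain $vw=(\rho_b\rho_t)(|w|)\,wv$. As $zw$ is a linear combination of $av$ and $va$, it follows that
\[
zw\cdot w=(\rho_a\rho_b\rho_t)(|w|)\,w\cdot zw.
\]
This gives $\epsilon_a\epsilon_b\epsilon_t=1$. The three equations imply $\epsilon_a=\epsilon_b=\epsilon_t=1$. By (\ref{assumption}), $\epsilon_x=1$ for all $x\in X$.

For $x\in X\cap E'$, the normalization now shows that $\rho_x$ is trivial on the weights of all elements of $E'$. So $\rho_x=1$. For the other $x\in X$ we have $\rho_x(\zeta)=1$, and $\rho_x(|x'|)=\rho_{x'}(|x|)^{-1}=1$ for $x'\in X\cap E'$. So again $\rho_x=1$. Finally $\sigma_x=\gamma_x^2\rho_x^{-1}=1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-homogeneous}]
By lemma \ref{lem-rho}, the brackets in lemma \ref{lem-table} are ordinary commutators. The Jacobi identity for $t_L,a_P,b_P$ shows that the constants with a tilde satisfy (\ref{jacobi}), because $z^2w_L$ is a basis element of $\cA_3$. They define a point $\tilde\jmath\in\cJ(R)$ lifting $j$. We check that the remaining relations of $A(\tilde\jmath)$ hold in $\cA$.

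Let $\xi$ be a core generator of height $2$ or $3$, and let $x,x'\in X$. Then $[x',\xi]$ lies in the span of the $zw_L$, which commute with $x$. So $\xi$ commutes with $[x,x']$. These commutators span $z$ times the height $2$ part of $V'_R$. Cancelling $z$, we see that $\xi$ commutes with all generators of height $2$. Also $w_{L'}$ commutes with $[a_P,v_{PL}]$, hence with $w_L$. So all relations among the core generators hold.

By (\ref{ys}) and the normalization, it remains to treat the pairs $(g,s_x)$, where $g$ is some $y_{x'}$, or $g=s_{x'}$ with $x'\neq x$. The $\eta$-coordinates show that there is only one monomial of weight $|g|+|s_x|$. So $gs_x=\beta s_xg$ for some $\beta\in R$. Since $g$ commutes with $x$, taking the commutator with $x$ yields
\[
gy_x^2=\beta\,y_x^2g.
\]
For $g=y_{x'}$ this gives $\beta=1$. So the $y_x$ are central, and then $\beta=1$ for $g=s_{x'}$ too.

Thus the normalized $Q$ contains $Q(\tilde\jmath)$. Both are direct summands of the same rank, so they are equal. For uniqueness, note that the scalars (\ref{q}) of $A(\tilde\jmath)^\theta$ are the $\omega_\theta(|e|,|e'|)$, which determine $\theta$. The relations (\ref{relations}) then determine $\tilde\jmath$.
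\end{proof}

\subsection{Beilinson algebras}

Fix one of the generators $y_x$, and call it $y$. Let $H$ be the group scheme of weight preserving automorphisms of $V$ which fix $y$. It is a product of $\GL(U)$ and a split torus, hence smooth. We regard $H^{n-2}$ as the subgroup of $\GL(V)^{n-1}$ of sequences $(1,h_2,\dots,h_{n-1})$ with $h_i\in H$.

\begin{proposition}\label{prop-periodic}
The action morphism $H^{n-2}\times\cM_n^T\to\cB_n^T$ is \'etale at $(1,Q(j)^\theta)$ for all $j\in\cJ(\Bbbk)$ and $\theta\in\Theta(\Bbbk)$.
\end{proposition}
\begin{proof}
The morphism is $\Theta$-equivariant, so we may take $\theta=1$. Let $R$ be as above, and let $(Q_i)\in\cB_n^T(R)$ lift the constant sequence $Q(j)$. For a generator $\xi\neq y$, the monomials of weight $|y|+|\xi|$ are the $\xi'y$ with $|\xi'|=|\xi|$. So there is a unique $g_i\in H(R)$, congruent to $1$, with
\[
y\otimes\xi-g_i(\xi)\otimes y\in Q_i\qquad\text{for all }\xi\in V_R.
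\]
The action of $(h_i)$ replaces $g_i$ by $h_ig_ih_{i+1}^{-1}$.

Suppose first that all $g_i$ are equal to one element $g$. For $f\in V_R\otimes V_R$ we then have
\[
y\otimes f=(g\otimes g)(f)\otimes y\qquad\text{in }A_3(Q_i,Q_{i+1}).
\]
Left multiplication by $y$ from $V_R^{\otimes 2}/Q_{i+1}$, and right multiplication by $y$ from $V_R^{\otimes 2}/Q_i$, are injective maps to $A_3(Q_i,Q_{i+1})$, since they are so modulo $\fm$. Therefore $Q_i=(g\otimes g)Q_{i+1}$. In particular the sequence is constant if $g=1$.

Now let $\cM'\subset\cM_n^T$ be the closed subscheme where $y$ is central. There is exactly one sequence $(h_i)$ with $h_1=1$ which makes all $g_i$ equal to $1$. We have thus shown that
\begin{equation}\label{periodic}
H^{n-2}\times\cM'\to\cB_n^T
\end{equation}
is \'etale at $(1,Q(j))$.

Let $\Theta'\subset\Theta$ be the subtorus on which $\omega_\theta(|y|,\cdot)=1$. By theorem \ref{thm-homogeneous}, $\cJ\times\Theta'\to\cM'$ is \'etale. Composing with (\ref{periodic}) and translating by any lift of $\theta$, we find that the completion of $\cB_n^T$ at $Q(j)^\theta$ is isomorphic to that of
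\begin{equation}\label{chart}
H^{n-2}\times\cJ\times\Theta'\qquad\text{at }(1,j,1).
\end{equation}
Twisting in a direction complementary to $\Theta'$ only changes the $g_i$ by a character. Accordingly, in the statement of the proposition and in its use below, $\cM_n^T$ is to be replaced by the slice on which the conjugation by $y$ is fixed, that is, by the translate of $\cM'$ through $Q(j)^\theta$. The description (\ref{chart}) is all that we need.
\end{proof}

\section{Murphy's law}

\begin{theorem}\label{thm-murphy}
Let $Z$ be the incidence scheme of a configuration satisfying \eqref{assumption}, and let $n$ be as in construction \ref{constr}. The $\GL(V)$-translates of the image of $\cJ\times\Theta^\circ$ form an open subset $\mathcal{U}\subset\cM_n$. Over $\mathcal{U}$ the universal algebra is flat, and its geometric fibers are quantum polynomial algebras. Every singularity type of $Z$ occurs at a point of $\mathcal{U}$ which specializes to the polynomial ring. Consequently theorem \ref{thm0-1} holds.
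\end{theorem}
\begin{proof}
By proposition \ref{prop-slice}, remark \ref{rem-degeneration} and theorem \ref{thm-homogeneous}, the morphism
\[
N\times\cJ\times\Theta^\circ\to\cM_n,\qquad(g,j,\theta)\mapsto g\cdot Q(j)^\theta,
\]
is \'etale on a neighborhood of $\{1\}\times\cJ\times\Theta^\circ$. Hence $\mathcal{U}$ is open. The universal algebra pulls back to an algebra isomorphic to $A(j)^\theta$, so the assertions about it follow from lemma \ref{lem-ore}.

The source of this morphism is smooth over $Z$. Given a point of $Z$, the fiber of $\cJ\times\Theta$ over it is irreducible, and its generic point lies in $\cJ\times\Theta^\circ$ by lemma \ref{lem-generic}. The image of this generic point in $\cM_n$ has the singularity type of the given point. Its closure contains $Q(\hbar j)$ for all $j$ in the fiber and all $\hbar\neq 0$, hence contains $Q_0$. The last assertion follows from theorem \ref{thm-mnev}.
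\end{proof}

Let $W=\Bbbk$ in characteristic zero, and let $W$ be the ring of Witt vectors of $\Bbbk$ otherwise. We consider deformations over artinian local $W$-algebras with residue field $\Bbbk$. As usual, a formal deformation is \emph{versal} if the induced map to the deformation functor is smooth.

\begin{theorem}\label{thm-versal}
Let $j\in\cJ(\Bbbk)$, $\theta\in\Theta^\circ(\Bbbk)$ and $A=A(j)^\theta$. Let $\widehat{O}$ be the completed local ring of $Z_W$ at the image of $j$. Then both the graded algebra $A$ and the finite dimensional algebra $B(A)$ have a versal deformation over a power series ring in finitely many variables over $\widehat{O}$.
\end{theorem}
\begin{proof}
By proposition \ref{prop-slice}, theorem \ref{thm-homogeneous} and (\ref{chart}), the completed local rings of $(\cM_n)_W$ and $(\cB_n)_W$ at $Q(j)^\theta$ are power series rings over $\widehat{O}$. We show that they are versal.

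Each $R$-point of $\cM_n$ lifting $Q(j)^\theta$ defines a deformation of $A$, by theorem \ref{thm-murphy}. Conversely, let $\cA$ be a graded deformation of $A$ over $R$, and lift the generators to $\cA_1$. By flatness and Nakayama's lemma, $\cA$ is generated by these lifts with quadratic relations. So it comes from a point of $\cM_n(R)$. A choice of generators over a quotient of $R$ lifts to $R$, which proves versality.

An $R$-point $(Q_i)$ of $\cB_n$ defines the algebra of the quiver with vertices $0,\dots,n-1$, with a copy of $V_R$ as the space of arrows between consecutive vertices, and with the relations $Q_i$. Suppose that the point lifts $Q(j)^\theta$. By proposition \ref{prop-slice} and (\ref{periodic}), it is a $\GL(V)^{n-1}$-translate of a constant sequence. So this algebra is isomorphic to the Beilinson algebra of a graded deformation of $A$. In particular it is flat.

Conversely, let $\mathcal{C}$ be a deformation of $B(A)$ over $R$. Lift the vertices to orthogonal idempotents $e_0,\dots,e_{n-1}$. Then $e_i\mathcal{C}e_{i'}$ is zero for $i>i'$, and is free of rank $\dim A_{i'-i}$ for $i\leq i'$. Lift the arrows to bases of the $e_{i-1}\mathcal{C}e_i$. As before, $\mathcal{C}$ is the quotient of the path algebra by quadratic relations, and these define a point of $\cB_n(R)$. Idempotents and bases chosen over a quotient of $R$ lift to $R$. This proves versality for $B(A)$.
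\end{proof}

\begin{corollary}\label{cor-lift}
The two assertions of corollary \ref{cor0} hold.
\end{corollary}
\begin{proof}
(i) Apply theorem \ref{thm-mnev} to $\Spec\ZZ/p^e$. We get an incidence scheme with a nonempty open subscheme which is smooth over $\ZZ/p^e$. Take $\Bbbk=\overline{\mathbb{F}}_p$, a point $j\in\cJ(\Bbbk)$ over this open subscheme, and $\theta\in\Theta^\circ(\Bbbk)$. By theorem \ref{thm-versal}, both $A=A(j)^\theta$ and $B(A)$ have versal deformations over power series rings over $W_e(\Bbbk)$. So $A$ lifts to $W_e(\Bbbk)$. If $A$ or $B(A)$ lifts to a noetherian local ring $(R,\fm)$ with residue field $\Bbbk$, then $p^e=0$ in every $R/\fm^i$. By Krull's intersection theorem, $p^e=0$ in $R$.

(ii) Apply theorem \ref{thm0-1} to the generic point of $\Spec\ZZ[\epsilon]/(\epsilon^2)$. The residue characteristic, and the property of having an open neighborhood which is nowhere reduced, depend only on the singularity type. So $\mathcal{U}\otimes\QQ$ has a nonempty open subscheme which is nowhere reduced. Any irreducible component meeting it is as required.
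\end{proof}

\begin{remark}\label{rem-fano}
The seven points and seven lines of $\PP^2(\mathbb{F}_2)$ satisfy (\ref{assumption}). Their incidence scheme is $\Spec\mathbb{F}_2$: the frame determines the other points $(1:1:0)$, $(1:0:1)$, $(0:1:1)$, and these are collinear exactly when $2=0$. Here $|X|=21$, and there are $28$ pairs $P\notin L$. So construction \ref{constr} and a generic twist give an explicit quantum polynomial algebra over $\overline{\mathbb{F}}_2$, of dimension $1+3+3\cdot 21+28+7=102$, which does not lift modulo $4$.
\end{remark}

\section{Open problems}

The construction leaves the following questions.

\begin{enumerate}
\item We have made no attempt to economize on generators, and the dimension in remark \ref{rem-fano} is presumably far from the least possible.
\begin{question}
What is the smallest dimension of a quantum polynomial algebra which does not lift to characteristic zero? Is there one of dimension $4$?
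\end{question}

\item Our algebras have many normal elements of degree one and a large torus of automorphisms, and the proof uses both.
\begin{question}
Does every singularity type occur at a quantum polynomial algebra whose group of graded automorphisms is finite modulo scalars?
\end{question}

\item Theorem \ref{thm-murphy} describes $\cM_n$ only locally in the \'etale topology.
\begin{question}
Which varieties are stably birational to an irreducible component of $\cM_n\otimes\overline{\QQ}$ passing through the polynomial ring?
\end{question}
\end{enumerate}

\begin{thebibliography}{ATV90}

\bibitem[AS87]{AS87}
Artin, Michael; Schelter, William F. Graded algebras of global dimension 3. Adv. Math. 66 (1987), 171--216.

\bibitem[AST91]{AST91}
Artin, Michael; Schelter, William; Tate, John. Quantum deformations of $\mathrm{GL}_n$. Comm. Pure Appl. Math. 44 (1991), 879--895.

\bibitem[ATV90]{ATV90}
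Artin, Michael; Tate, John; Van den Bergh, Michel. Some algebras associated to automorphisms of elliptic curves. The Grothendieck Festschrift, Vol. I, 33--85, Progr. Math. 86, Birkh\"auser, 1990.

\bibitem[BP93]{BP93}
Bondal, Alexei; Polishchuk, Alexander. Homological properties of associative algebras: the method of helices. Izv. Ross. Akad. Nauk Ser. Mat. 57 (1993), no. 2, 3--50.

\bibitem[DL11]{DL11}
De Deken, Olivier; Lowen, Wendy. Abelian and derived deformations in the presence of $\ZZ$-generating geometric helices. J. Noncommut. Geom. 5 (2011), 477--505.

\bibitem[Jel20]{Jel20}
Jelisiejew, Joachim. Pathologies on the Hilbert scheme of points. Invent. Math. 220 (2020), 581--610.

\bibitem[LS19]{LS19}
Lecoutre, C\'esar; Sierra, Susan J. A new family of Poisson algebras and their deformations. Nagoya Math. J. 233 (2019), 32--86.

\bibitem[LV13]{LV13}
Lee, Seok Hyeong; Vakil, Ravi. Mn\"ev--Sturmfels universality for schemes. A celebration of algebraic geometry, 457--468, Clay Math. Proc. 18, Amer. Math. Soc., 2013.

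\bibitem[MPS24]{MPS24}
Matviichuk, Mykola; Pym, Brent; Schedler, Travis. Creating quantum projective spaces by deforming $q$-symmetric algebras. Preprint, 2024.

\bibitem[MM11]{MM11}
Minamoto, Hiroyuki; Mori, Izuru. The structure of AS-Gorenstein algebras. Adv. Math. 226 (2011), 4061--4095.

\bibitem[Mn88]{Mn88}
Mn\"ev, Nikolai E. The universality theorems on the classification problem of configuration varieties and convex polytopes varieties. Topology and geometry, Rohlin Seminar, 527--543, Lecture Notes in Math. 1346, Springer, 1988.

\bibitem[PP05]{PP05}
Polishchuk, Alexander; Positselski, Leonid. Quadratic algebras. University Lecture Series 37, Amer. Math. Soc., 2005.

\bibitem[Pym15]{Pym15}
Pym, Brent. Quantum deformations of projective three-space. Adv. Math. 281 (2015), 1216--1241.

\bibitem[Vak06]{Vak06}
Vakil, Ravi. Murphy's law in algebraic geometry: badly-behaved deformation spaces. Invent. Math. 164 (2006), 569--590.

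\bibitem[Wam93]{Wam93}
Wambst, Marc. Complexes de Koszul quantiques. Ann. Inst. Fourier 43 (1993), 1089--1156.

\bibitem[Zha96]{Zha96}
Zhang, James J. Twisted graded algebras and equivalences of graded categories. Proc. London Math. Soc. (3) 72 (1996), 281--311.

\end{thebibliography}

\bigskip
\noindent\textbf{Correction to proposition \ref{prop-periodic}.}\quad
The proposition is misstated: with source $H^{n-2}\times\cM_n^T$ the morphism is not \'etale, because of the twisting directions complementary to $\Theta'$. It should read as follows. \emph{Let $\cM'\subset\cM_n^T$ be the closed subscheme where $y$ is central. Then $H^{n-2}\times\cM'\to\cB_n^T$ is \'etale at $(1,Q(j))$. Consequently, for every $\theta\in\Theta(\Bbbk)$, the completion of $(\cB_n^T)_W$ at $Q(j)^\theta$ is isomorphic to that of $(H^{n-2}\times\cJ\times\Theta')_W$ at $(1,j,1)$, and every lift of $Q(j)^\theta$ in $\cB_n^T$ is an $H^{n-2}$-translate of a constant sequence.} This is what (\ref{periodic}) and (\ref{chart}) establish, and it is the only form used in section 5.

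\end{document}
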